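\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\bh}{{\mathbf h}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\bz}{{\mathbf z}}
\newcommand{\bZ}{{\mathbf Z}}
\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\adj}{adj}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{The classification of semifield flocks\\ in characteristic at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every odd $q\geq 5$ and every $n$ we determine the pairs of $q$-polynomials $f,g$ over $\F_{q^n}$ such that $g(x)^2-4xf(x)$ is a non-square for all $x\neq 0$. Earlier results for general $n$ needed $q$ to grow quadratically with $n$. It follows that in characteristic at least $5$ every semifield flock of a quadratic cone is linear or of Kantor--Knuth type, and every finite commutative semifield of dimension two over its middle nucleus is isotopic to a Dickson semifield.
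\end{abstract}

\section{Introduction}

Throughout the paper $q$ is a power of an odd prime $p$ and $n$ is a positive integer. We identify the $\F_q$-linear maps of $\F_{q^n}$ with the \emph{$q$-polynomials} $\sum_{i=0}^{n-1}a_ix^{q^i}$, $a_i\in\F_{q^n}$. Following \cite{LR}, two $q$-polynomials $f$ and $g$ form a \emph{Cohen--Ganley pair} if
\begin{equation}
\label{start}
g(x)^2-4xf(x)\ \text{ is a non-square of $\F_{q^n}$ for every } x\in\F_{q^n}^*.
\end{equation}
The \emph{kernel} of the pair is the largest subfield of $\F_{q^n}$ over which both maps are linear.

Let $V$ be the space of polynomials of degree at most $2$ in $\F_{q^n}[Y]$. Condition \eqref{start} says that all non-zero elements of the $n$-dimensional $\F_q$-subspace
\[U_{f,g}=\{xY^2+g(x)Y+f(x)\colon x\in\F_{q^n}\}\]
of $V$ are irreducible quadratics. If $\ell_1,\ell_2\in\F_{q^n}[Y]$ are linearly independent and of degree at most $1$, then the linear map
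\begin{equation}
\label{subst}
Y^2\mapsto \ell_1^2,\qquad Y\mapsto \ell_1\ell_2,\qquad 1\mapsto \ell_2^2
\end{equation}
of $V$ multiplies all discriminants by a non-zero square. Two pairs are \emph{equivalent} if their subspaces correspond under such a map.

We study the problem of finding all Cohen--Ganley pairs up to equivalence. It goes back to 1982, when Cohen and Ganley \cite{CG} showed that these pairs describe the finite commutative semifields of dimension two over their middle nucleus. The same pairs describe the semifield flocks of the quadratic cone of $\PG(3,q^n)$, the translation ovoids of $Q(4,q^n)$ and the good eggs of $\PG(4n-1,q)$; see \cite{BL,LR} and Section \ref{geom}. With $m$ a non-square of $\F_{q^n}$, the known examples of these objects arise from the following pairs:
\begin{enumerate}
\item $f(x)=-mx^{q^j}$, $g(x)=0$, with $0\leq j<n$ (\cite{Dickson}),
\item $f(x)=-m^{-1}x-mx^9$, $g(x)=x^3$, with $q=3$ (\cite{CG}),
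\item $f(x)=-x^9$, $g(x)=x^{27}$, with $q=3$ and $n=5$ (\cite{PW,BLP}).
\end{enumerate}
A pair equivalent to one in the first family will be called \emph{of Dickson type}.

For $g=0$ the problem is solved by applying the next theorem of Carlitz to $f(x)/f(1)$.

\begin{theorem}[\cite{Carlitz}]
Let $F\colon\F_{q^n}\rightarrow\F_{q^n}$ satisfy $F(0)=0$ and $F(1)=1$. If $(F(x)-F(y))/(x-y)$ is a non-zero square whenever $x\neq y$, then $F$ is a field automorphism.
\end{theorem}

More generally, Thas \cite{Thas87} proved that a pair is of Dickson type whenever $U_{f,g}$ does not span $V$ over $\F_{q^n}$. Without this assumption, the best general result known to us is due to Ball, Blokhuis and Lavrauw, with an improvement by Lavrauw for prime $q$. It rests on estimates for character sums.

\begin{theorem}[\cite{BBL,Lav}]
\label{old}
A Cohen--Ganley pair of $q$-polynomials over $\F_{q^n}$ is of Dickson type if $q\geq 4n^2-8n+2$, or if $q$ is a prime and $q>2n^2-(4-2\sqrt3)n+(3-2\sqrt3)$.
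\end{theorem}

Computer searches have settled the remaining cases with $n\leq 4$ and the case $q=3$, $n=5$; see Lavrauw and Rodgers \cite{LR} and the references there. For a fixed kernel all these results cover only finitely many values of $n$, so they do not give the classification in any odd characteristic. In Section \ref{section-proof} we remove the dependence on $n$.

\begin{theorem}
\label{main}
Let $q\geq 5$ be odd and let $n$ be any positive integer. Then every Cohen--Ganley pair of $q$-polynomials over $\F_{q^n}$ is of Dickson type.
\end{theorem}

Since additive maps are $p$-polynomials, this solves the problem completely in every characteristic $p\geq5$. In characteristic $3$ it solves it for all kernels other than $\F_3$. The bound on $q$ is sharp, because for $n\geq 3$ the subspace given by the second family above spans $V$. We do not classify the pairs with kernel $\F_3$.

\medskip

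Our approach is related to the method by which Csajb\'ok, Marino and Polverino \cite{CMP} extended Carlitz's theorem in a different direction. They turn information on the set of quotients $f(x)/x$ into identities between symmetric functions of this set. For exponents with base $q$ digits $0$ and $1$ these functions are explicit polynomials in the conjugates of the coefficients of $f$; a determinantal form of such identities is given by Pepe \cite{Pepe}. Here we consider the two quotients $f(x)/x$ and $g(x)/x$ together. Similar symmetric functions appear as the coefficients of
\begin{equation}
\label{product}
\prod_{x\in\F_{q^n}^*/\F_q^*}\left(t^2+\frac{g(x)}{x}\,t+\frac{f(x)}{x}\right).
\end{equation}
Up to a constant this product is a Moore determinant, and only exponents with digits $0,1,2$ occur in it.

The cofactors of this determinant parametrize a rational curve. In Section \ref{curve} we show that \eqref{start} forces a certain polynomial on this curve to have more zeros than its degree allows. This kind of count goes back to Stepanov \cite{Stepanov}, and the comparison of a moving point with its Frobenius image to St\"ohr and Voloch \cite{SV}. In Section \ref{section-proof} we use the smallness of the digits to replace $t,t^q,\ldots,t^{q^{n-1}}$ by independent variables. We deduce that two conjugates of a quadratic form have a common factor, which is the type of conclusion that character sums provide for large $q$ in \cite{BBL}. The consequences for semifields, flocks, ovoids and eggs are collected in Section \ref{geom}.

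\section{Background and preliminary results}
\label{prelim}

In proving Theorem \ref{main} we may replace $\F_q$ by the kernel of the pair. If then $n=1$, the space $U_{f,g}$ consists of the multiples of one polynomial $(Y+b)^2-m$, with $m$ a non-square, and the pair is of Dickson type with $j=0$. Hence, until the end of Section \ref{section-proof}, we assume that
\begin{center}
\emph{$(f,g)$ is a Cohen--Ganley pair over $\F_{q^n}$ with kernel $\F_q$, and $n\geq 2$.}
\end{center}
We put $U=U_{f,g}$ and denote by $\K$ an algebraic closure of $\F_{q^n}$.

For a quadratic form $Q$ we write $Q(\bz,\bz')$ for the symmetric bilinear form with $Q(\bz,\bz)=Q(\bz)$. This applies in particular to $\disc(aY^2+bY+c)=b^2-4ac$. Over any field, a polynomial $P$ of degree at most $2$ satisfies $(P')^2-2PP''=\disc P$, and hence
\begin{equation}
\label{root}
P(y)=0\quad\Longrightarrow\quad \disc P=P'(y)^2.
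\end{equation}

\begin{lemma}
\label{tangent}
If $P_0\in V\setminus\{0\}$ and $\disc P_0=0$, then $\disc(P_0,P)\neq 0$ for all $P\in U\setminus\{0\}$.
\end{lemma}
\begin{proof}
Up to a scalar, $P_0=(Y-a)^2$ with $a\in\F_{q^n}$, or $P_0=1$. Then $-\frac12\disc(P_0,P)$ is $P(a)$ or the coefficient of $Y^2$ in $P$, respectively. Neither is zero for an irreducible quadratic $P$.
\end{proof}

Let $L$ be the set of the monic polynomials $Y^2+(g(x)/x)Y+f(x)/x$, $x\in\F_{q^n}^*$; they represent the points of the linear set defined by $U$. The \emph{weight} of $\mu\in L$ is $w(\mu)=\dim_{\F_q}(U\cap\F_{q^n}\mu)$. The elements of $L$ are irreducible, so their roots in $\K$ are simple and no two of them share a root.

We need the following consequence of the theorem on directions. The \emph{maximum field of linearity} of a $q$-polynomial is the largest subfield over which it is linear.

\begin{theorem}[\cite{BBBSS,Ball}, see also {\cite[Section 1]{CMP}}]
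\label{directions}
If $h$ is a $q$-polynomial over $\F_{q^n}$, $n\geq2$, with maximum field of linearity $\F_q$, then $h(x)/x$ takes at least $q^{n-1}+1$ values on $\F_{q^n}^*$.
\end{theorem}

\begin{lemma}
\label{weightone}
Some element of $L$ has weight one.
\end{lemma}
\begin{proof}
For all but at most $n$ elements $\lambda\in\F_{q^n}$, every monomial occurring in $f$ or in $g$ also occurs in $h=f+\lambda g$. For such a $\lambda$ the maximum field of linearity of $h$ is $\F_q$. Since $h(x)/x$ is determined by the element of $L$ corresponding to $x$, Theorem \ref{directions} gives $|L|\geq q^{n-1}+1$. If all weights were at least two, then $|L|\leq (q^n-1)/(q^2-1)<q^{n-1}$.
\end{proof}

Fix an $\F_q$-basis $P_1,\ldots,P_n$ of $U$. Let $R_1(Y)=(P_1(Y),\ldots,P_n(Y))$, and let $R_i(Y)$ be obtained from $R_1(Y)$ by raising all coefficients to the power $q^{i-1}$. The index $i$ is always read modulo $n$; in particular, the indices $0$ and $n$ have the same meaning. For a vector $\bz$ of length $n$ over an extension of $\K$, put
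\[\pi_i(\bz)=R_i(Y)\cdot\bz,\qquad Q_i(\bz)=\disc \pi_i(\bz).\]
Thus $\pi_i(\bz)$ is a polynomial of degree at most $2$ in $Y$, and $\pi_i(\bz)'$ will denote its derivative with respect to $Y$. The map $\pi_1$ identifies $\F_q^n$ with $U$. The quadratic form $Q_{1+j}$ is obtained from $Q_1$ by raising its coefficients to the power $q^j$. Taking $q$-th powers of vectors entrywise, we have
\begin{equation}
\label{frob}
R_{i+1}(y^q)=R_i(y)^q,\qquad Q_{i+1}(\bz^q)=Q_i(\bz)^q.
\end{equation}

Let $Y_1,\ldots,Y_n$ be indeterminates and consider the matrix with rows $R_1(Y_1),\ldots,R_n(Y_n)$. Denote its determinant by $D$ and the vector of cofactors of its $i$-th row by $\bc_i$, so that
\begin{equation}
\label{cof}
R_i(Y_i)\cdot\bc_i=D,\qquad R_l(Y_l)\cdot\bc_i=0\quad\text{for } l\neq i.
\end{equation}
The polynomial
\[\Delta_i=Q_i(\bc_i)\]
is the discriminant of $D$ with respect to $Y_i$, and it does not involve $Y_i$.

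Now let $t$ be an indeterminate and put $t_i=t^{q^{i-1}}$ for $1\leq i\leq n$. Then $R_i(t_i)=R_1(t)^{q^{i-1}}$. By Moore's formula (see \cite[Lemma 3.51]{LN}), the determinant of $(h_j^{q^{i-1}})_{1\leq i,j\leq r}$ is the product of the combinations $c_1h_1+\ldots+c_rh_r$, where $(c_1,\ldots,c_r)$ runs over a suitable set of representatives of the points of $\PG(r-1,q)$. Writing $\theta_r=(q^r-1)/(q-1)$, we obtain
\begin{equation}
\label{moore}
D(t_1,\ldots,t_n)=c\prod_{\mu\in L}\mu(t)^{\theta_{w(\mu)}},\qquad c\in\F_{q^n}^*.
\end{equation}
Up to the factor $c$ this is the product \eqref{product}, and its degree is $2\theta_n$. In particular, the rows $R_1(t_1),\ldots,R_n(t_n)$ are linearly independent over $\K(t)$.

\medskip

We close the section with the lemma that will allow us to pass from the $t_i$ back to the $Y_i$. We call a pair of quadratic forms \emph{degenerate} on a two-dimensional space if one of the two restrictions is singular, or if the two restrictions are linearly dependent. This property is not affected by extending the ground field.

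\begin{lemma}
\label{free}
Let $F$ be a field of odd characteristic and let $y$ be algebraic over $F$ of odd degree at least $5$. Let $H_0,H_1$ be quadratic forms and $l_0,l_1,l_2$ linear forms on a three-dimensional $F$-space. Put $l(Y)=l_0+l_1Y+l_2Y^2$ and suppose $l(y)\neq0$. If $(H_0,H_1)$ is degenerate on $\ker l(y)$ over $F(y)$, then it is degenerate on $\ker l(Y)$ over $F(Y)$.
\end{lemma}
\begin{proof}
We will use the fact that an element of odd degree over a field keeps its degree over any quadratic extension of that field.

In matrix notation, $H_i$ is singular on the kernel of a non-zero linear form $l$ if and only if $l\adj(H_i)\,l^T=0$. The polynomial $l(Y)\adj(H_i)\,l(Y)^T\in F[Y]$ has degree at most $4$, so if it vanishes at $y$, then it is zero and we are done. We are also done if $H_0$ and $H_1$ are linearly dependent on the whole space. Thus we may assume that $H_1$ is non-singular on $\ker l(y)$ and that
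\begin{equation}
\label{split}
H_0-\kappa H_1=l(y)\,l^*
\end{equation}
for some $\kappa\in F(y)$ and some non-zero linear form $l^*$.

First suppose that $\det(H_0-XH_1)\in F[X]$ is not the zero polynomial. It has $\kappa$ as a root, so $[F(\kappa):F]\leq3$, and $[F(y):F(\kappa)]$ is odd and greater than $1$. The form $H_0-\kappa H_1$ splits into linear factors over an extension $F'$ of $F(\kappa)$ of degree at most $2$. One of these factors, say $\lambda$, is proportional to $l(y)$. The coordinates of $\lambda\wedge l(Y)$ are polynomials of degree at most $2$ over $F'$ which vanish at $y$. They are zero, since $y$ has degree at least $3$ over $F'$. Hence $\ker l(Y)=\ker\lambda$ over $F'(Y)$, and on this space $H_0=\kappa H_1$.

Now suppose that $\det(H_0-XH_1)$ is the zero polynomial. Then $\det H_1=0$, so $H_1$ has rank $2$ and its radical is not contained in $\ker l(y)$. Over the algebraic closure of $F$ choose coordinates with $l(y)=X_3$ and $H_1=X_1X_2$, and write $l^*=c_1X_1+c_2X_2+c_3X_3$. By \eqref{split} the form $XH_1+l(y)l^*$ is singular for all $X$, and its determinant is a non-zero multiple of $c_1c_2X-c_3X^2$. Hence $c_1c_2=c_3=0$, so $l^*$ divides $H_1$ and therefore also $H_0$. Over an extension of $F$ of degree at most $2$ we can now write $H_0=\lambda\lambda_0$ and $H_1=\lambda\lambda_1$, with $\lambda$ proportional to $l^*$. By \eqref{split}, $l(y)$ is proportional to $\lambda_0-\kappa\lambda_1$. The polynomial $\det(\lambda_0,\lambda_1,l(Y))$ has degree at most $2$ and vanishes at $y$, so it is zero. Hence $\lambda_0$ and $\lambda_1$ are linearly dependent on $\ker l(Y)$, and so are $H_0$ and $H_1$.
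\end{proof}

\section{Preliminary results about the curve of cofactors}
\label{curve}

Let $\hat\bu\in\K[t]^n$ be obtained from $\bc_n$ by the substitution $Y_i=t_i$. Up to sign, its $j$-th entry is the Moore determinant of the polynomials $P_l(t)$ with $l\neq j$, and so it has degree $2\theta_{n-1}$. By \eqref{frob} the same substitution turns $\bc_1$ into $\pm\hat\bu^q$. Let $G$ be the greatest common divisor of the entries of $\hat\bu$ and put
\[\bu=\hat\bu/G,\qquad \bv=\bu^q,\qquad M=R_1(t)\cdot\bv.\]
The entries of $\bu$ have degree $d=2\theta_{n-1}-\deg G$. From \eqref{cof} we get
\begin{equation}
\label{kernels}
R_i(t_i)\cdot\bu=0\quad(1\leq i\leq n-1),\qquad R_i(t_i)\cdot\bv=0\quad(2\leq i\leq n),
\end{equation}
and $M=\pm D(t_1,\ldots,t_n)/G^q$. Since $\theta_n=q\theta_{n-1}+1$, it follows that
\begin{equation}
\label{degM}
\deg M=qd+2.
\end{equation}
By \eqref{moore} every root of $M$ is a root of an element of $L$.

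\begin{lemma}
\label{local}
Let $a\in\K$ be a root of $\mu\in L$ and put $\varepsilon=t-a$. Then $a$ is a simple root of $M$, and the following hold.
\begin{enumerate}
\item If $w(\mu)=1$, then $G(a)\neq0$ and $\bu(a)=c\bz$, where $c\in\K^*$, $\bz\in\F_q^n$ and $\pi_1(\bz)$ is a non-zero multiple of $\mu$.
\item If $w(\mu)\geq2$, then $\varepsilon^{q-1}$ divides the three coefficients of $\pi_1(\bu)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A change of the basis of $U$ replaces each $R_i$ by $R_iT$ and $\bu$ by a non-zero constant multiple of $T^{-1}\bu$, for some $T\in\mathrm{GL}(n,q)$. It leaves $G$, $M$ and $\pi_1(\bu)$ unchanged up to non-zero constants. So, with $w=w(\mu)$, we may assume $P_j=\lambda_j\mu$ for $1\leq j\leq w$, where $\lambda_j\in\F_{q^n}^*$.

The elements of $U$ vanishing at $a$ are exactly those of $\langle P_1,\ldots,P_w\rangle_{\F_q}$. By Moore's formula, the order at $a$ of the $j$-th entry of $\hat\bu$ is $\theta_{w-1}$ for $j\leq w$ and $\theta_w$ for $j>w$. Hence $G$ has order $\theta_{w-1}$ at $a$, and $M$ has order $\theta_w-q\theta_{w-1}=1$. Moreover, the entry $u_j$ of $\bu$ has order $0$ for $j\leq w$ and order $q^{w-1}$ for $j>w$. For $w=1$ this gives the first assertion.

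For $w\geq 2$ it gives $\pi_1(\bu)\equiv\sigma\mu(Y)\pmod{\varepsilon^q}$, where $\sigma=\sum_{j\leq w}\lambda_ju_j$. Substituting $Y=t$ and using \eqref{kernels}, we find $\sigma\mu(t)\equiv0\pmod{\varepsilon^q}$. As $a$ is a simple root of $\mu$, we conclude that $\varepsilon^{q-1}$ divides $\sigma$.
\end{proof}

For $i=0,1$ define the following elements of $\K[t]$:
\[A_i=Q_i(\bu),\qquad B_i=Q_i(\bu,\bv),\qquad C_i=Q_i(\bv).\]
The forms $Q_i$ do not vanish on $\F_q^n\setminus\{\mathbf 0\}$. Hence Lemma \ref{weightone} and the first part of Lemma \ref{local} give
\begin{equation}
\label{nonzero}
A_0A_1C_0C_1\neq0.
\end{equation}
By \eqref{frob} we have $C_1=A_0^q$. By \eqref{kernels}, $t$ is a root of $\pi_1(\bu)$ and $t_n$ is a root of $\pi_0(\bv)$. In view of \eqref{root}, the polynomials
\[\xi=A_0^{(q+1)/2},\qquad \zeta=\pi_1(\bu)'(t)\cdot\pi_0(\bv)'(t_n)\]
therefore satisfy
\begin{equation}
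\label{squares}
\xi^2=A_0C_1,\qquad \zeta^2=A_1C_0.
\end{equation}
Finally, put
\[J=A_0B_1-A_1B_0,\qquad \bu^*=\xi(\xi+\zeta)\,\bu-J\,\bv.\]
The next proposition is the central step of the paper.

\begin{proposition}
\label{identity}
If $q\geq5$, then $Q_1(\bu^*)=0$.
\end{proposition}
\begin{proof}
Since $C_1=\xi A_0^{(q-1)/2}$, we have $Q_1(\bu^*)=\xi\,\Theta$, where
\begin{equation}
\label{Theta}
\Theta=\xi(\xi+\zeta)^2A_1-2(\xi+\zeta)JB_1+A_0^{(q-1)/2}J^2\in\K[t].
\end{equation}
The degree of $A_i$ is at most $2d$, the degrees of $B_i$, $\xi$ and $\zeta$ are at most $(q+1)d$ (for $\zeta$ use \eqref{squares}), and the degree of $J$ is at most $(q+3)d$. Hence
\begin{equation}
\label{degTheta}
\deg\Theta\leq(3q+5)d.
\end{equation}
We claim that $M^4$ divides $\Theta$. By Lemma \ref{local} it is enough to show that $\varepsilon^4$ divides $\Theta$, where $\varepsilon=t-a$ and $a$ is a root of some $\mu\in L$.

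Suppose $w(\mu)\geq2$. Then $\varepsilon^2$ divides $\pi_1(\bu)$, so $\varepsilon^4\mid A_1$, $\varepsilon^2\mid B_1$ and $\varepsilon^2\mid J$. Thus $\varepsilon^4$ divides each term of \eqref{Theta}.

Suppose $w(\mu)=1$ and write $\bu(a)=c\bz$ as in Lemma \ref{local}, so that $\bv(a)=c^q\bz$. Let $P=\pi_0(\bz)$ and let $\alpha\in\K$ satisfy $\alpha^q=a$. Raising the coefficients of $P$ to the $q$-th power gives $\pi_1(\bz)$. Hence $P$ is an irreducible quadratic over $\F_{q^n}$ with root $\alpha$, and $\pi_1(\bz)'(a)=P'(\alpha)^q$. By irreducibility, $a^{q^{n-1}}=\alpha^{q^n}$ is the \emph{other} root of $P$, so $P'(a^{q^{n-1}})=-P'(\alpha)$. Therefore
\[\xi(a)=\bigl(c^2P'(\alpha)^2\bigr)^{(q+1)/2}=\bigl(cP'(\alpha)\bigr)^{q+1}\neq0,\]
\[\zeta(a)=cP'(\alpha)^q\cdot\bigl(-c^qP'(\alpha)\bigr)=-\xi(a),\]
and so $\varepsilon$ divides $\xi+\zeta$.

Write $\bv=\lambda\bu+\varepsilon\bh$, with $\lambda=c^{q-1}$ and $\bh\in\K[t]^n$. The quadratic form $\Psi=A_0Q_1-A_1Q_0$ has coefficients in $\K[t]$ and vanishes at $\bu$. Using \eqref{squares} we get
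\[J=\Psi(\bu,\bv)=\varepsilon\Psi(\bu,\bh),\qquad \xi^2-\zeta^2=\Psi(\bv)=2\lambda J+\varepsilon^2\Psi(\bh).\]
It follows that
\[2\bu^*=\bigl((\xi+\zeta)^2+\xi^2-\zeta^2\bigr)\bu-2J\bv\equiv2J(\lambda\bu-\bv)\equiv\mathbf 0\pmod{\varepsilon^2}.\]
Hence $\varepsilon^4$ divides $Q_1(\bu^*)=\xi\,\Theta$. Since $\xi(a)\neq0$, it divides $\Theta$, and the claim is proved.

By \eqref{degM} the degree of $M^4$ is $4qd+8$, which exceeds $(3q+5)d$ when $q\geq5$. So \eqref{degTheta} forces $\Theta=0$.
\end{proof}

\begin{remark}
The vector $\bu^*$ has a geometric origin, which the proofs do not use. In general the double cover $\eta^2=Q_0Q_1$ of the line $\langle\bu,\bv\rangle$ is a curve of genus one. Over $\K(t,\sqrt{A_0})$ it has a point $\mathcal P$ above $\bu$ and a point $\mathcal P'$ above $\bv$. The polynomial $\Theta$ appears when one computes the point $2\mathcal P-\mathcal P'$ with the group law.
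\end{remark}

Let $F=\K(t^q)$ and let $W\subseteq F^n$ be the common kernel of the rows $R_i(t_i)$ with $2\leq i\leq n-1$ (for $n=2$, $W=F^2$). These rows have entries in $F$ and are independent, so $\dim_FW=2$.

\begin{proposition}
\label{degenerate}
If $q\geq5$, then the pair $(Q_0,Q_1)$ is degenerate on $W$.
\end{proposition}
\begin{proof}
By \eqref{kernels} we have $\bv\in W$; complete it to a basis $\be,\bv$ of $W$. The vector $\bu$ lies in the $\K(t)$-span of $W$. It is not a multiple of $\bv$, because $R_1(t)\cdot\bu=0\neq M$. Hence
\[\bu=\rho\,(\be+\tau\bv),\qquad \rho,\tau\in\K(t),\quad\rho\neq0.\]
The polynomial $\pi_1(\be+\tau\bv)\in F(\tau)[Y]$ is non-zero by \eqref{nonzero} and has $t$ as a root, so $[\K(t):F(\tau)]\leq2$. Since $[\K(t):F]=q$ is odd, $\tau$ has degree $q$ over $F$.

For $i=0,1$ write $Q_i(\be+X\bv)=C_i\,\phi_i(X)$, where $\phi_i\in F[X]$ is a monic quadratic. In the next formulas $\phi_i$ and $\phi_i'$ are evaluated at $\tau$. We have $A_i=\rho^2C_i\phi_i$ and $B_i=\frac12\rho\, C_i\phi_i'$. Put $\eta=\xi\zeta/(\rho^2C_0C_1)$. Then \eqref{squares} gives $\eta^2=\phi_0\phi_1$ and
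\[\bu^*=\rho^3C_0C_1\Bigl((\phi_0+\eta)(\be+\tau\bv)-\tfrac12(\phi_0\phi_1'-\phi_1\phi_0')\,\bv\Bigr).\]
If $s_1,s_2$ are the roots of $\phi_1(X)$, then $Q_1(X_1\be+X_2\bv)=C_1(X_2-s_1X_1)(X_2-s_2X_1)$. By Proposition \ref{identity} there is therefore an $s\in\{s_1,s_2\}$ with
\begin{equation}
\label{rel}
2(\tau-s)(\phi_0+\eta)=\phi_0\phi_1'-\phi_1\phi_0'.
\end{equation}
Put $T=\tau-s$ and define $\beta,\gamma,\delta\in F(s)$ by
\[\phi_1(X+s)=X^2+\beta X,\qquad \phi_0(X+s)=X^2+\gamma X+\delta.\]
The right-hand side of \eqref{rel} equals $(\gamma-\beta)T^2+2\delta T+\beta\delta$, so \eqref{rel} becomes
\[-2T\eta=2T^3+(\beta+\gamma)T^2-\beta\delta.\]
Square this equation and substitute $\eta^2=(T^2+\beta T)(T^2+\gamma T+\delta)$. The terms in $T^6$ and $T^5$ cancel, leaving
\[\bigl((\beta-\gamma)^2-4\delta\bigr)T^4-8\beta\delta\,T^3-2\beta\delta(\beta+\gamma)\,T^2+\beta^2\delta^2=0.\]
As $[F(s):F]\leq2$ and $q$ is odd, $T$ has degree $q\geq5$ over $F(s)$. So all coefficients vanish, that is, $\beta\delta=0$ and $(\beta-\gamma)^2=4\delta$. If $\beta=0$, then $Q_1$ is singular on $W$. If $\delta=0$, then $\beta=\gamma$, and $Q_0$ and $Q_1$ are proportional on $W$.
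\end{proof}

\section{Proof of the main theorem}
\label{section-proof}

In this section $q\geq5$. We first transfer Proposition \ref{degenerate} to the independent variables $Y_1,\ldots,Y_n$.

\begin{proposition}
\label{discsquare}
Each $\Delta_i$ is the square of a non-zero element of $\K[Y_1,\ldots,Y_n]$.
\end{proposition}
\begin{proof}
Let $\mathcal W$ be the common kernel of the rows $R_i(Y_i)$, $2\leq i\leq n-1$, over $\K(Y_1,\ldots,Y_n)$. We first show that $(Q_0,Q_1)$ is degenerate on $\mathcal W$. For $n=2$ this is Proposition \ref{degenerate}. For $n\geq3$ and $2\leq j\leq n-1$ consider the $n-2$ rows
\begin{equation}
\label{rows}
R_2(Y_2),\ \ldots,\ R_j(Y_j),\ R_{j+1}(Y_j^q),\ \ldots,\ R_{n-1}(Y_j^{q^{n-1-j}}).
\end{equation}
They are independent, since they specialize to $R_2(t_2),\ldots,R_{n-1}(t_{n-1})$. We prove by induction on $j$ that the pair is degenerate on their common kernel.

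For $j=2$ this is Proposition \ref{degenerate}, with $t^q$ renamed $Y_2$. Assume it for some $j\leq n-2$. The element $y=Y_j$ has degree $q$ over the field $\K(Y_2,\ldots,Y_{j-1},Y_j^q)$. The rows of \eqref{rows} other than $R_j(Y_j)$ are defined over this field, and their common kernel has dimension three. Apply Lemma \ref{free} to the restrictions of $Q_0$, $Q_1$ and $R_j(Y)$ to this kernel. It shows that the pair remains degenerate when $R_j(Y_j)$ is replaced by $R_j(Y)$ in \eqref{rows}, with $Y$ a new indeterminate. Renaming $(Y,Y_j^q)$ as $(Y_j,Y_{j+1})$ gives the statement for $j+1$. The case $j=n-1$ is the assertion about $\mathcal W$.

By \eqref{cof} the vectors $\bc_0$ and $\bc_1$ lie in $\mathcal W$. They specialize to $G\bu$ and $\pm G^q\bv$, so by \eqref{nonzero} none of $\Delta_0$, $\Delta_1$, $Q_1(\bc_0)$, $Q_0(\bc_1)$ is zero. The last two are squares by \eqref{root} and \eqref{cof}. According as $Q_0$ is singular on $\mathcal W$, $Q_1$ is singular on $\mathcal W$, or the two forms are dependent on $\mathcal W$, we have
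\[\Delta_0\,Q_0(\bc_1)=Q_0(\bc_0,\bc_1)^2,\quad \Delta_1\,Q_1(\bc_0)=Q_1(\bc_0,\bc_1)^2,\quad\text{or}\quad \Delta_0\Delta_1=Q_1(\bc_0)\,Q_0(\bc_1).\]
So one of $\Delta_0$, $\Delta_1$, $\Delta_0\Delta_1$ is a square.

Consider the ring automorphism of $\K[Y_1,\ldots,Y_n]$ which acts on $\K$ as $c\mapsto c^q$ and sends each $Y_i$ to $Y_{i+1}$. It permutes the rows $R_i(Y_i)$ cyclically, so it sends $D$ to $\pm D$ and $\Delta_i$ to $\Delta_{i+1}$. Hence, in all three cases, every product $\Delta_i\Delta_{i+1}$ is a non-zero square. An irreducible polynomial dividing one $\Delta_i$ to an odd power would then divide all of them. This is impossible, since $\Delta_i$ does not involve $Y_i$. As $\K$ is algebraically closed, the result follows.
\end{proof}

Let $\bZ=(Z_1,\ldots,Z_n)$ be a vector of indeterminates and regard the forms $Q_i$ as elements of $\K[\bZ]$.

\begin{proposition}
\label{factor}
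Every irreducible factor of $Q_1$ of multiplicity one divides $Q_{1+j}$ for some $j$ with $1\leq j\leq n-1$.
\end{proposition}
\begin{proof}
Let $a$ be a root of an element of $L$ of weight one and let $\bz=(z_1,\ldots,z_n)\in\F_q^n$ be as in Lemma \ref{local}. For $2\leq i\leq n$ the element $a^{q^{i-1}}$ is a simple root of $\pi_i(\bz)$. By Hensel's lemma, $\pi_i(\bZ)$ has a root $y_i\in\K[[Z_1-z_1,\ldots,Z_n-z_n]]$ with constant term $a^{q^{i-1}}$. These roots generate the field
\[E=\K(\bZ)(y_2,\ldots,y_n)=\K(\bZ)\bigl(\sqrt{Q_2},\ldots,\sqrt{Q_n}\bigr).\]
The vector $\bc_1(y_2,\ldots,y_n)$ has constant term $\pm\hat\bu(a)^q$, which is non-zero by Lemma \ref{local}. Hence the rows $R_2(y_2),\ldots,R_n(y_n)$ are independent. Their common kernel contains both this vector and $\bZ$, so $\bc_1(y_2,\ldots,y_n)=\rho\bZ$ for some $\rho\in E^*$. Then
\[\rho^2Q_1(\bZ)=\Delta_1(y_2,\ldots,y_n),\]
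and Proposition \ref{discsquare} shows that $Q_1$ is a square in $E$. By Kummer theory, $Q_1\prod_{i\in I}Q_i$ is a square in $\K(\bZ)$ for some $I\subseteq\{2,\ldots,n\}$. The assertion follows by unique factorization.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}

Let $S$ be the $\F_{q^n}$-subspace of $V$ spanned by $U$. If $\dim S=1$, then $U=S$ and the kernel is $\F_{q^n}$, contrary to our assumptions. Since $\pi_1$ maps $\K^n$ onto $S\otimes\K$, the rank of $Q_1$ equals the rank of $\disc$ on $S$. There are two cases.

\subsection*{Case $\dim S=3$}

Here $Q_1$ has rank $3$, so it is irreducible. By Proposition \ref{factor} we have $Q_{1+j}=cQ_1$ with $c\in\K^*$ and $1\leq j\leq n-1$. Evaluating on $\F_q^n$ gives $(\disc P)^{q^j-1}=c$ for all $P\in U\setminus\{0\}$. Put $h=\gcd(j,n)<n$ and let $\delta$ be the discriminant of a fixed non-zero element of $U$. Then $\delta^{-1}\disc$ takes values in $\F_{q^h}$ on $U$, and so does its bilinear form on $U\times U$.

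Choose a basis of $V$ contained in $U$ and let $V'$ be its $\F_{q^h}$-span. The Gram matrix of $\delta^{-1}\disc$ in this basis belongs to $\mathrm{GL}(3,q^h)$. It follows that the coordinates of every element of $U$ lie in $\F_{q^h}$, that is, $U\subseteq V'$. Every ternary quadratic form over a finite field has a non-trivial zero, so there is a $P_0\in V'\setminus\{0\}$ with $\disc P_0=0$. The map $P\mapsto\delta^{-1}\disc(P_0,P)$ is $\F_q$-linear from $U$ to $\F_{q^h}$, and it is injective by Lemma \ref{tangent}. This contradicts $h<n$, so the case does not occur.

\subsection*{Case $\dim S=2$}

This case is covered by \cite{Thas87}, but it also follows quickly from Proposition \ref{factor}. By Lemma \ref{tangent} the form $\disc$ is non-singular on $S$. Hence $\disc=\lambda_1\lambda_2$ on $S\otimes\K$, where $\lambda_1,\lambda_2$ are independent linear forms. By \eqref{start} both are injective on $U$.

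Apply Proposition \ref{factor} to the factor $\lambda_2\circ\pi_1$ of $Q_1$ and evaluate on $\F_q^n$. We obtain $c\in\K^*$, $1\leq j\leq n-1$ and $i\in\{1,2\}$ such that
\begin{equation}
\label{final}
\lambda_2(P)=c\,\lambda_i(P)^{q^j}\qquad\text{for all }P\in U.
\end{equation}
The equation $X=cX^{q^j}$ has fewer than $q^n$ solutions, so $i=1$.

Suppose that $\disc$ has no non-trivial zero on $S$. Then its two factors are conjugate over $\F_{q^n}$ up to a scalar, that is, $\lambda_2(P)=c'\lambda_1(P)^{q^n}$ on $S$ for some $c'\in\K^*$. By \eqref{final} the $q^n-1$ non-zero values of $\lambda_1$ on $U$ satisfy $X^{q^n-q^j}=c/c'$. This equation has only $q^{n-j}-1$ distinct solutions, a contradiction.

So $S$ is spanned by two polynomials of discriminant zero. We may take them to be $\ell_1^2$ and $\ell_2^2$, with $\ell_1,\ell_2$ as in \eqref{subst}, numbered so that $\lambda_1$ and $\lambda_2$ are proportional to the first and second coordinate in this basis. The first coordinate maps $U$ bijectively onto $\F_{q^n}$, and \eqref{final} gives
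\[U=\{x\,\ell_1^2-mx^{q^j}\ell_2^2\colon x\in\F_{q^n}\}\]
for some $m\in\F_{q^n}$. Taking $x=1$ shows that $m$ is a non-square. Hence the pair is of Dickson type. \qed

\section{Commutative semifields, flocks, ovoids and eggs}
\label{geom}

A finite \emph{semifield} is a finite division algebra with identity, not necessarily associative. Its \emph{middle nucleus} is the field of elements $y$ with $(x\circ y)\circ z=x\circ(y\circ z)$ for all $x,z$. Its \emph{centre} is the field of elements which commute and associate with all elements. Two multiplications $\circ$ and $\star$ are \emph{isotopic} if $\gamma(x\circ y)=\alpha(x)\star\beta(y)$ for some additive bijections $\alpha,\beta,\gamma$.

A Cohen--Ganley pair defines a commutative semifield $\mathbb S(f,g)$ on $\F_{q^n}\times\F_{q^n}$ by
\[(x,y)\circ(u,v)=\bigl(xv+yu+g(xu),\ yv-f(xu)\bigr).\]
The pair $(-mx^{q^j},0)$ gives a field for $j=0$ and a \emph{Dickson semifield} for $0<j<n$.

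\begin{theorem}[\cite{CG}]
\label{CGthm}
A finite commutative semifield of dimension two over its middle nucleus has odd order. If its middle nucleus is $\F_{q^n}$ and its centre is $\F_q$, then it is isotopic to $\mathbb S(f,g)$ for a Cohen--Ganley pair of $q$-polynomials over $\F_{q^n}$.
\end{theorem}

\begin{theorem}
Let $\mathbb S$ be a finite commutative semifield of dimension two over its middle nucleus. If the centre of $\mathbb S$ is not $\F_3$, in particular if the characteristic is not $3$, then $\mathbb S$ is isotopic to a Dickson semifield.
\end{theorem}
\begin{proof}
Modulo $U_{f,g}$ we have
\[(xY-y)(uY-v)\equiv-\bigl(xv+yu+g(xu)\bigr)Y+\bigl(yv-f(xu)\bigr).\]
So, up to isotopy, $\mathbb S(f,g)$ is the multiplication of polynomials of degree at most $1$ followed by the projection onto $V/U_{f,g}$. The map \eqref{subst} is induced on products by the linear map $Y\mapsto\ell_1$, $1\mapsto\ell_2$. Hence equivalent pairs give isotopic semifields. The size of the middle nucleus is an isotopy invariant, so $\mathbb S$ is not isotopic to a field, and the result follows from Theorems \ref{CGthm} and \ref{main}.
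\end{proof}

A \emph{flock} of the cone $X_0X_1=X_2^2$ of $\PG(3,q^n)$ is a partition of its points other than the vertex into $q^n$ conics. A \emph{semifield flock} is, up to a collineation, a flock cut out by the planes
\[xX_0+f(x)X_1+g(x)X_2+X_3=0,\qquad x\in\F_{q^n},\]
with $f$ and $g$ additive. These planes define a flock exactly when \eqref{start} holds, and the \emph{kernel} of the flock is the kernel of $(f,g)$. The pair $(-mx^{q^j},0)$ gives a \emph{linear} flock for $j=0$ and a \emph{Kantor--Knuth} flock for $0<j<n$. The maps \eqref{subst} are induced by collineations fixing the cone, so Theorem \ref{main} can be restated as follows.

\begin{theorem}
\label{flocks}
In odd characteristic, every semifield flock whose kernel is not $\F_3$ is linear or a Kantor--Knuth flock. In particular, this holds for all semifield flocks of $\PG(3,p^h)$ with $p\geq5$. \qed
\end{theorem}

We use two more known correspondences; the definitions and a summary can be found in \cite[Section 6]{LR}. By \cite{Lun}, the translation ovoids of $Q(4,q^n)$ with kernel containing $\F_q$ arise from the semifield flocks of $\PG(3,q^n)$ with kernel containing $\F_q$. Linear flocks give elliptic quadrics and Kantor--Knuth flocks give Kantor ovoids. By \cite{Thas99} (see also \cite{LP}), for $q$ odd the good eggs of $\PG(4n-1,q)$ arise from the same flocks, and linear flocks give elementary eggs. Theorem \ref{flocks} therefore yields the following.

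\begin{corollary}
Let $q\geq5$ be odd and let $n$ be any positive integer.
\begin{enumerate}
\item A translation ovoid of $Q(4,q^n)$ with kernel containing $\F_q$ is an elliptic quadric or a Kantor ovoid. In particular, there are no other translation ovoids of $Q(4,p^h)$ for $p\geq5$.
\item A good egg of $\PG(4n-1,q)$ is elementary or of Kantor--Knuth type. \qed
\end{enumerate}
\end{corollary}

\section*{Open problems}

Two questions are left open by our method.

\begin{enumerate}
\item Does every semifield flock with kernel $\F_3$ arise from one of the three families listed in the Introduction? By \cite{LR} this holds for $n\leq5$. For $q=3$ the proof of Proposition \ref{identity} still shows that $M^4$ divides $\Theta$, but it only bounds the degree of the quotient by $2d-8$.
\item For $q\geq5$, what is the largest dimension of an $\F_q$-subspace which spans $V$ and whose non-zero elements are irreducible quadratics? Theorem \ref{main} shows that it is less than $n$.
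\end{enumerate}

\end{document}
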